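# The Erdős–Purdy conjecture on congruent simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$, a set of $n$ points in $\mathbb R^d$ contains $O_d(n^{d/2})$ congruent copies of any finite pattern, and $O_d(n^{d/2-1/6})$ copies if $d$ is odd. Lenz configurations attain both bounds. This proves the conjecture of Erdős and Purdy and of Agarwal and Sharir, with no loss in the exponent.

## 1. Introduction

In dimensions $d\ge4$, repeated distances are maximised by Lenz configurations, which lie on mutually orthogonal circles and, for odd $d$, one 2-sphere. Swanepoel [S] showed that this essentially remains true when every point chooses its own favourite distance. Whether Lenz configurations are also optimal for larger patterns is a question going back to Erdős and Purdy [EP].

Let $C(d,k,n)$ be the maximum number of mutually congruent simplices with $k$ vertices spanned by $n$ points in $\mathbb R^d$. Put
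$$\theta(d)=\begin{cases}d/2&d\text{ even},\\ d/2-1/6&d\text{ odd}.\end{cases}$$
The conjecture of Erdős–Purdy and Agarwal–Sharir [AS], as formulated in [FK, Conjecture 1], is that $C(d,k,n)=O_d(n^{\min\{k,\theta(d)\}})$ for $d\ge4$ and $k\le d$. It is trivial for $k\le d/2$, where finer results on regular simplices are known [CDL, CL]. For $k>d/2$ the best previous results were these.

* Agarwal and Sharir [AS] proved the bound $O(n^{d/2+\varepsilon})$ for $d\le7$ and $k\le d-1$. They also proved $C(5,3,n)=\Theta(n^{7/3})$ and $C(4,4,n)=O(n^{20/9+\varepsilon})$.
* Frankl and Kupavskii [FK] proved the general bound $O(n^{5d/8+k/8+\varepsilon})$, which is $O(n^{3d/4+\varepsilon})$ for $k=d$. They proved the conjecture for $(d,k)=(7,4)$, and up to $n^\varepsilon$ for $k=\lfloor d/2\rfloor+1$.

We prove the whole conjecture.

**Theorem 1.** *Let $d\ge4$. For $1\le k\le d$,*
$$C(d,k,n)=\Theta_d\big(n^{\min\{k,\theta(d)\}}\big).$$
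*Moreover, $n$ points in $\mathbb R^d$ contain $O_d(n^{\theta(d)})$ congruent copies of any finite set.*

The condition $d\ge4$ is necessary: for $d=2,3$, Erdős's lattice constructions have more than $O(n^{\theta(d)})$ unit distances.

**Corollary 2.** *Let $d\ge4$.*

1. *Any $n$ points in $\mathbb R^d$ contain $O_d(n^{\theta(d)+1})$ similar copies of any finite set.*
2. *For $2\le k<d$, the maximum number of complete $k$-vertex subdigraphs in a favourite distance digraph on $n$ points of $\mathbb R^d$ is $\Theta_d(n^{\min\{k,\theta(d)\}})$.*

For large $d$, the previous exponent in part 1 was about $3d/4+2$ [FK].

**Method.** Section 3 treats $k\le d-2$ and configurations on spheres. As in [AS, FK], partitioning leads to a linear program on a graph. We first discard every vertex that is determined by the others. The program then has value strictly below $\theta(d)$ unless a Lenz circle splits off.

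For $k\in\{d-1,d\}$ we prove a two-sided version of the Elekes–Tóth bound [ET] for nondegenerate incidences. Its hypothesis holds automatically when no vertex is determined by the others. Iterating a bound for pairs was used in [FK] for unit distance graphs without $K_{t,t}$, and was suggested there as a route to the conjecture. Dimensions 4 and 5 need one further saving, which we obtain by adapting an idea of Zahl [Z].

## 2. Partitioning tools

Implied constants may depend on dimensions and on the complexity of the semialgebraic sets involved, but never on their coefficients.

A *cell* is a connected semialgebraic real-analytic submanifold of $\mathbb R^N$ on which every coordinate projection has constant rank. We use the following standard facts [BCR] about a semialgebraic set of bounded complexity. It splits into boundedly many cells of bounded complexity. Its projections and fibres have bounded complexity. If it is finite, it has bounded size. If its dimension is less than $N$, it lies in a hypersurface of bounded degree.

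We also use three published theorems. The third is needed only for $d=4,5$.

**Theorem A** (Guth [G]). *Given finitely many hypersurfaces of bounded degree in $\mathbb R^m$ and $D\ge1$, there is a nonzero polynomial $g$ of degree at most $D$ such that each of the $O(D^m)$ components of $\{g\ne0\}$ meets an $O(1/D)$ fraction of them.*

**Theorem B** (Clarkson et al. [CEGSW]). *A given distance occurs $O(n^{4/3})$ times among $n$ points on a 2-sphere.*

**Theorem C** (Zahl [Z, §3]). *For every $\varepsilon>0$ there is $D_0$ with the following property. Take $N$ circles in $\mathbb R^3$, at most $N^{2/3}$ of them on any algebraic surface of degree at most $D_0$. They can be cut into $O_\varepsilon(N^{4/3+\varepsilon})$ arcs, any two of which share at most one point.*

Theorem A also holds with weights: approximate the weights by multiplicities, and make repeated varieties distinct by adjoining points to them.

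**Lemma 2.1.** *Let $V$ be a cell and $\varphi$ a coordinate projection to $\mathbb R^m$ with rank $m\ge1$ on $V$. Take boundedly many finite weighted families of sets $S\subset V$, each $S$ of bounded complexity and with $\dim\varphi(S)<m$. For $D\ge1$ there is a polynomial $g$ of degree $O(D)$ such that:*

* *$V_0=V\cap\{g\circ\varphi=0\}$ has dimension less than $\dim V$;*
* *each of the $O(D^m)$ **classes** $V\cap\varphi^{-1}(\Omega)$, with $\Omega$ a component of $\{g\neq0\}$, meets an $O(1/D)$ fraction of each family.*

*Proof.* Enclose each $\varphi(S)$ in a hypersurface of bounded degree. Apply Theorem A to each family and multiply the polynomials. The dimension drops on $V_0$ because $\varphi|_V$ is a submersion. ∎

A hyperplane *crosses* a set if it meets the set without containing it. The next lemma is a variant of known cutting constructions; compare [AS, AAEZ].

**Lemma 2.2.** *Let $Z\subset\mathbb R^N$ have bounded complexity and dimension at most $m$. Let $\mu$ be a finitely supported probability measure on hyperplanes, and let $r\ge1$, $\varepsilon>0$. Then $Z$ has a partition into $O_\varepsilon(r^{m+\varepsilon})$ parts such that:*

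1. *the hyperplanes crossing any one part have mass at most $1/r$;*
2. *from any circle one can delete $O_\varepsilon(r^{1+\varepsilon})$ points so that every remaining arc lies in one part or misses $Z$.*

*Proof.* Induct on $m$, using singletons when $m=0$. We may assume that $Z$ is a cell $V$ of dimension $m$. By analyticity, a hyperplane not containing $V$ meets it in dimension less than $m$. Apply Lemma 2.1 to these intersections, with a large constant $D$.

Partition $V_0$ by induction on $m$, with $\varepsilon/2$ in place of $\varepsilon$. Each class is crossed by mass at most $C/D$. For each class, recursively partition $V$ with parameter $Cr/D$, using the normalised measure on the hyperplanes crossing that class. Intersect the resulting parts with the class. Stop when the parameter is at most 1 or no crossing mass remains. This gives property 1.

Let $T(r)$ bound the number of parts and $A(r)$ the number of points deleted from a circle. On a circle, $g\circ\varphi$ vanishes identically or has $O(D)$ zeros, so the circle meets $O(D)$ classes. Hence
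$$T(r)\le CD^mT(Cr/D)+O_D(r^{m-1+\varepsilon/2}),\qquad A(r)\le CD\,A(Cr/D)+O_D(r^{1+\varepsilon/2}).$$
Since $C$ does not depend on $D$, taking $D$ large gives both bounds. ∎

## 3. Spherical configurations, and simplices with at most $d-2$ vertices

A *distance system* in $\mathbb R^d$ is the set of all tuples $(x_1,\dots,x_k)$ with prescribed distances $|x_i-x_j|$. A *Gram system* is the set of all tuples with prescribed inner products $\langle x_i,x_j\rangle$, including $i=j$. Every Gram system lies in a distance system. Throughout, $k$ is bounded. For a set $V$ of tuples, let
$$N_V(n)=\max_{|A_1|,\dots,|A_k|\le n}|V\cap(A_1\times\dots\times A_k)|.$$

**Proposition 3.1.** *We have $N_\Sigma(n)=O(n^{\theta(d)})$ if*

* *(a) $\Sigma$ is a Gram system in $\mathbb R^d$ and $d\ge2$, or*
* *(b) $\Sigma$ is a distance system in $\mathbb R^d$, $d\ge4$ and $k\le d-2$.*

Call a nonempty set $V$ of tuples *flexible* if, for every point of $V$ and every $i$, some regular curve in $V$ through that point changes only $x_i$. If a cell is not flexible, then for some $i$ the map forgetting $x_i$ is an immersion, by constancy of rank. That map therefore has fibres of bounded size.

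**Lemma 3.2.** *In a flexible subset of a Gram system in $\mathbb R^d$ with $k\ge1$, the vectors $x_1,\dots,x_k$ are linearly independent and $k\le d-1$.*

*Proof.* A linear relation is determined by the Gram matrix, so it holds identically. No vector occurring in it could move alone. Also, when only $x_1$ moves, its velocity is orthogonal to all of $x_1,\dots,x_k$. ∎

Let $V$ be a flexible cell in a distance system. Let $\pi_i(x)=x_i$, and let $d_i\ge1$ be the rank of $\pi_i$ on $V$. Define a graph on $\{1,\dots,k\}$ by joining distinct $i,j$, written $i\sim j$, if $(\pi_i,\pi_j)$ has rank less than $d_i+d_j$. For a set $T$ of vertices, let $R(T)$ consist of the vertices neither in $T$ nor adjacent to $T$.

**Lemma 3.3.** *Suppose that $T$ is independent and that $T$ and $R=R(T)$ are nonempty. Put $u=d-\sum_{i\in T}(d_i+1)$. The tuples $(x_j)_{j\in R}$ map into a Gram system in $\mathbb R^u$, by an injective map on each coordinate. Moreover $|R|\le u-1$, and $d_j\le u-1$ for $j\in R$.*

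*Proof.* Let $W_i$ be the direction space of the affine hull of $\pi_i(V)$. Suppose $i,j$ are distinct and nonadjacent. Locally, $(\pi_i,\pi_j)$ is a submersion onto the product of the two images. So $|x_i-x'_j|^2$ is constant on an open set of pairs $(x,x')\in V\times V$, and hence on all of $V\times V$ by analyticity. It follows that $W_i\perp W_j$. Also $\pi_i(V)$ lies on a sphere, so $\dim W_i\ge d_i+1$, and likewise for $j$.

Thus $U=(\sum_{i\in T}W_i)^\perp$ has dimension at most $u$ and contains $W_j$ for all $j\in R$. This gives $d_j\le u-1$.

Fix $o\in\pi_i(V)$ for some $i\in T$. The vectors $x_j-o$, $j\in R$, have a constant Gram matrix and constant components in $U^\perp$. Their components in $U$ therefore form a flexible subset of a Gram system. Apply Lemma 3.2. ∎

**Lemma 3.4.** *Let $d\ge4$, and let $V$ be a flexible cell in a system of type (a) or (b), with all $d_i\ge2$. There are $\lambda_i\ge0$ with*
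$$d_i\lambda_i+\sum_{j\sim i}\lambda_j\ge1\quad\text{for all }i,\qquad \sum_i d_i\lambda_i<\frac d2-\frac16.$$

*Proof.* By linear programming duality, it suffices to show that $\sum p_i<d/2-1/6$ whenever
$$p_i\ge0,\qquad d_ip_i+\sum_{j\sim i}p_j\le d_i\quad\text{for all }i.$$
Write $p(\cdot)$ for total weight and $N[i]$ for the closed neighbourhood of $i$. The constraint says
$$p(N[i])\le d_i-(d_i-1)p_i. \tag{1}$$
In particular, $p(N[i])<(d_i+1)/2$ if $p_i>1/2$.

Build an independent set $S$ greedily: while $R(S)$ contains a vertex of weight greater than $1/2$, add a heaviest vertex of $R(S)$. If $S=\emptyset$, then $\sum p_i\le k/2\le(d-1)/2$. If $S$ and $R(S)$ are both nonempty, Lemma 3.3 gives
$$\sum p_i<\sum_{i\in S}\frac{d_i+1}2+\frac{|R(S)|}2\le\frac{d-1}2.$$

Suppose now that $R(S)=\emptyset$. Let $i$ be the last vertex added, $T=S\setminus\{i\}$ and $R=R(T)$. Then $i\in R\subset N[i]$, and $i$ is heaviest in $R$. Combining $p(R)\le|R|p_i$ with (1) gives
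$$p(R)\le\psi(|R|,d_i),\qquad\text{where }\psi(a,b)=\frac{ab}{a+b-1}.$$
The function $\psi$ is nondecreasing in each of $a,b\ge1$. Also $\psi(a,a)\le a/2+1/3$ for $a\ge2$, with strict inequality for $a>2$.

If $T\ne\emptyset$, Lemma 3.3 gives $u-1\ge d_i\ge2$ and $p(R)\le\psi(u-1,u-1)\le u/2-1/6$. The other vertices have total weight less than $(d-u)/2$, by (1). This suffices.

If $T=\emptyset$, then $R$ contains all $k$ vertices. In case (a) we have $k,d_i\le d-1$. In case (b) we have $k\le d-2$ and $d_i\le d$. In both cases $p(R)\le\psi(d-1,d-1)<d/2-1/6$. ∎

*Proof of Proposition 3.1.* Write $\theta=\theta(d)$. We prove the bound for all $V\subset\Sigma$ of bounded complexity, by induction on $d$, then on $k$, then on $\dim V$. The case $k=1$ is trivial. We may assume that $V$ is a cell. If it is not flexible, forget a suitable vertex and use induction on $k$.

So let $V$ be flexible and $k\ge2$. If $d\le3$, Lemma 3.2 forces $d=3$ and $k=2$, and Theorem B applies after normalising the two vectors. Assume $d\ge4$.

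Suppose some $d_i=1$. Since $x_i$ can move alone, $(\pi_i,\pi_j)$ has rank $d_j+1$ for every $j\ne i$. Thus $i$ is isolated. Lemma 3.3 with $T=\{i\}$ and induction on $d$ give
$$N_V(n)\le n\cdot O(n^{\theta(d-2)})=O(n^\theta).$$

Otherwise take $\lambda_i$ from Lemma 3.4, and put $\theta'=\sum d_i\lambda_i<\theta$. We describe a splitting step at vertex $i$, for sets with $|A_j|\le n_j$ and a parameter $D\geq 1$ with $D^{d_i}\le n_i$.

Let $\varphi$ consist of $d_i$ coordinates of $x_i$ that have rank $d_i$ on $V$. For $j\sim i$ and $a\in A_j$, the set $V\cap\{x_j=a\}$ has $\varphi$-image of dimension less than $d_i$. Apply Lemma 2.1 to these families. Each class is compatible with only $O(n_j/D)$ points of $A_j$. The class of a tuple depends only on $x_i$. So we can divide the relevant points of $A_i$ into $O(D^{d_i})$ groups, each belonging to one class and of size at most $n_i/D^{d_i}$. Apart from the tuples in $V_0$, we obtain $O(D^{d_i})$ subproblems with these smaller sets.

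Perform this step successively for $i=1,\dots,k$ with $D=B^{\lambda_i}$, where $B$ is a large constant. This produces $O(B^{\theta'})$ subproblems, and by the choice of the $\lambda_i$ all their sets have size $O(n/B)$. The $O_B(1)$ exceptional sets $V_0$ are covered by induction on $\dim V$. Hence, for $n\ge n_0(B)$,
$$N_V(n)\le CB^{\theta'}N_V(Cn/B)+O_B(n^\theta),$$
with $C$ independent of $B$. Choose $B\geq 2C$ with $C^{1+\theta}B^{\theta'-\theta}\le1/2$. Then $N_V(n)=O(n^\theta)$. ∎

## 4. A calculus of exponents

We use pointwise information to keep track of exponents, in the spirit of [Ha, Hr].

Consider a sequence of finite probability spaces with parameters $n=n_\nu\to\infty$. All objects may depend on $\nu$, but dimensions and complexities stay bounded. Each random variable takes $n^{O(1)}$ values. Limits are taken along a fixed nonprincipal ultrafilter. An event is *null* if its probability tends to 0, and *positive* otherwise. "Almost surely" means outside a null event.

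For random variables $u,v,w$, define the random quantities
$$h(u\mid w)=-\log_n\Pr(u\mid w),\qquad I(u;v\mid w)=h(u\mid w)-h(u\mid v,w).$$
Here the probability is evaluated at the values that actually occur, and $w$ may be absent. The chain rule $h(u,v\mid w)=h(u\mid w)+h(v\mid u,w)$ holds exactly, and $I$ is symmetric in $u,v$.

Write $a\lesssim b$ if $\{a>b+\varepsilon\}$ is null for every $\varepsilon>0$, and $a\approx b$ if also $b\lesssim a$. Such a relation holds *on* $E$ if the exceptional events have null intersection with $E$.

**(I1)** If $S(w)$ is a set of at most $n^{b+o(1)}$ values, then $h(u\mid w)\lesssim b$ on $\{u\in S(w)\}$. Indeed, the values in $S(w)$ with conditional probability below $n^{-b-\varepsilon}$ have total mass at most $n^{-\varepsilon+o(1)}$. In particular, all our quantities are almost surely bounded.

**(I2)** We have $h(u\mid v,w)\lesssim h(u\mid w)$. This follows from $\mathbb E\,n^{-I(u;v\mid w)}\le1$ and Markov's inequality. Consequently $I(u;f\mid w)\lesssim I(u;v\mid w)$ when $f$ is a function of $(v,w)$.

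**(I3)** Suppose that $\Pr(u\in S(w_0))\le n^{-t}$ for each fixed value $w_0$. Then $I(u;w)\gtrsim t$ on $\{u\in S(w)\}$. Indeed, $\mathbb E[1_{u\in S(w)}n^{-I(u;w)}]\le n^{-t}$.

**(I4)** Conditioning the space on a positive event $E$ changes our quantities by $\approx0$ on $E$. Indeed, $h(u\mid1_E)-h(u)=h(1_E\mid u)-h(1_E)\approx0$, by (I1).

**(I5)** Suppose that, given $w$, every product of sets of size at most $M$ contains $O(M^\sigma)$ possible values of $(u_1,\dots,u_s)$, for every $M$. Then
$$h(u_1,\dots,u_s\mid w)\lesssim\sigma\max_l h(u_l\mid w).$$
Indeed, at most $n^b$ values of $u_l$ satisfy $h(u_l\mid w)\le b$. Apply (I1) for each $b$ in a fine finite grid.

**Conditional versions.** Propositions 5.1 and 5.2 have hypotheses of the form "for every choice of certain functions, a certain event is null". They remain true with all quantities conditioned on a variable $w$, provided these functions may also depend on $w$.

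To see this, choose the worst functions for each value of $w$, and let $\eta(w)$ be the resulting conditional probability. Then $\mathbb E\eta\to0$. If the conditional conclusion fails by $\varepsilon$ with probability at least $2c$, we can choose values $w_\nu$ with $\eta(w_\nu)\to0$ and conditional failure probability at least $c$. The spaces conditioned on these values contradict the unconditional statement.

**Nested partitions.** Let $p$ be a random point of a set $Z$ of bounded complexity and dimension $m$, and let $\Pi$ be a random hyperplane through $p$. Fix $\delta>0$. Starting from $\{Z\}$, repeatedly refine each part by Lemma 2.2, using $r=n^\delta$ and the normalised law of $\Pi$ on the hyperplanes crossing that part. Let the $\varepsilon$ of the lemma tend to 0 slowly.

For $t=0,\delta,2\delta,\dots$ we obtain nested partitions into at most $n^{mt+o(1)}$ parts. Each fixed part is crossed by $\Pi$ with probability at most $n^{-t}$. Each circle in $Z$ splits into at most $n^{t+o(1)}$ points and arcs, each lying in one part. Let $z_t$ be the part containing $p$. By (I1) and (I3),
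$$h(z_t)\lesssim mt,\qquad I(\Pi;z_t)\gtrsim t\ \text{ on }\{z_t\not\subset\Pi\}. \tag{2}$$

## 5. Incidence inequalities

### 5.1 A two-sided bound

A *flag of gap $\gamma$* is a random pair $P\subset Q$ of linear subspaces of $\mathbb R^N$, of fixed dimensions, with $\dim P\ge1$ and $\dim Q-\dim P=\gamma$. It is *reduced* if:

* **(R1)** for every function $f(Q)\subsetneq Q$, the event $P\subset f(Q)$ is null;
* **(R2)** for every function $g(P)\supsetneq P$, the event $g(P)\subset Q$ is null.

Here $f$ and $g$ are arbitrary functions whose values are subspaces.

**Proposition 5.1.** *A reduced flag of gap $\gamma$ satisfies $h(P,Q)\lesssim m\,I(P;Q)$ in each of the following cases:*

* *(a) $m=\gamma+1$.*
* *(b) $m=\gamma\ge1$ and $N=m+2$; $P$ is spanned by $(1,p)$, where $p$ lies in an $m$-dimensional set $Z\subset\mathbb R^{m+1}$ of bounded complexity; and no three values of $Q$ contain a common subspace of dimension $m$.*

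*Proof.* Induct on $\gamma$. If $\gamma=0$, then $P=Q$ and equality holds. Let $\gamma\ge1$.

If the claim fails, there are constants $\alpha$ and $\delta>0$ such that, after conditioning on a positive event,
$$I(P;Q)\lesssim\alpha,\qquad h(P,Q)\gtrsim m\alpha+2m\delta. \tag{3}$$
The flag is still reduced.

In case (b), the values of $P$ and $Q$ correspond to points of $Z$ and hyperplanes. In case (a), intersect all values with a generic subspace of codimension $\dim P-1$. Then project generically to $\mathbb R^{\gamma+2}$ and take a generic affine chart. This represents the values as points and hyperplanes in $Z=\mathbb R^m$, and preserves both incidence and non-incidence. In either case, form the variables $z_t$ of (2). They are functions of $P$.

Call $t$ *good* if $\{P\subset f\}$ is null for every function $f(Q,z_t)\subsetneq Q$. By (R1), $0$ is good.

Let $t$ be good. Almost surely $z_t$ contains the point of another value $P'\ne P$, since otherwise $z_t$ determines the proper subspace $P$ of $Q$. Choose $P'$ as a function of $P$. By (R2), almost surely $P+P'\not\subset Q$. So (2) gives $I(Q;z_t)\gtrsim t$, and therefore
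$$I(P;Q\mid z_t)=I(P;Q)-I(Q;z_t)\lesssim\alpha-t. \tag{4}$$
In particular $t\le\alpha$. Hence we can fix a good $t$ such that $t+\delta$ is not good. Write $z=z_t$ and $z'=z_{t+\delta}$.

Choose a function $F(Q,z')\subsetneq Q$, of the least possible fixed dimension, such that $E=\{P\subset F\}$ is positive. Put $\gamma'=\dim F-\dim P<\gamma$. On $E$, the flag $(P,F)$ is reduced conditionally on $z'$. Indeed, (R1) follows from minimality, and (R2) follows because $F\subset Q$ and $z'$ is a function of $P$.

By (I2), $I(P;F\mid z')\lesssim I(P;Q\mid z')=h(Q\mid z')-h(Q\mid P)\lesssim I(P;Q\mid z)$. Induction and (4) therefore give
$$h(P,F\mid z')\lesssim(\gamma'+1)(\alpha-t)\quad\text{on }E. \tag{5}$$

It remains to bound the cost of recovering $Q$ from $F$. Let $s=m-1-\gamma'\ge0$. Given $(Q,z)$, draw $P^*=(P_1,\dots,P_s)$ from the conditional law of $P$, independently of each other and of everything else.

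Since $t$ is good, the mean of $\max_{f\subsetneq Q}\Pr(P\subset f\mid Q,z)$ tends to 0. So, almost surely, each $P_l$ enlarges $F+P_1+\dots+P_{l-1}$ unless that space already equals $Q$. The final sum thus has dimension at least $\dim P+m-1$. In case (a) it equals $Q$. In case (b) it determines $Q$ up to two choices. Hence $h(Q\mid P^*,F,z')\approx0$, and
$$h(Q\mid F,z')\approx h(P^*\mid F,z')-h(P^*\mid Q,F,z')\lesssim\sum_{l=1}^s\big(h(P_l\mid z)-h(P_l\mid Q,z)\big)\lesssim s(\alpha-t).$$
The last step uses (4) and the fact that $(P_l,Q,z)$ has the same law as $(P,Q,z)$.

Together with (2) and (5), this shows that on $E$
$$h(P,Q)\lesssim h(z')+h(P,F\mid z')+h(Q\mid F,z')\lesssim m(t+\delta)+m(\alpha-t)=m\alpha+m\delta.$$
This contradicts (3). ∎

### 5.2 Pairs at a fixed distance

Let $\mathcal M$ be $\mathbb R^m$ or the unit sphere $S^m\subset\mathbb R^{m+1}$, with $m\ge2$. Call $x,y\in\mathbb R^m$ *related* if $|x-y|=\rho$, where $\rho>0$ is given. Call $x,y\in S^m$ *related* if $\langle x,y\rangle=\kappa$, where $0<|\kappa|<1$ is given.

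**Proposition 5.2.** *Let $(x,y)$ be a random related pair satisfying the following condition.*

> $(*)$ *For all $\mathcal M$-valued functions $y',y''$ of $y$, the event that $y,y',y''$ are distinct and all related to $x$ is null. The same holds with $x$ and $y$ exchanged.*

*Then $h(x,y)\lesssim m\,I(x;y)$.*

*Proof.* In $\mathbb R^m$ put $a_x=(1,x,|x|^2)$ and $b_y=(|y|^2-\rho^2,-2y,1)$. On $S^m$ put $a_x=(1,x)$ and $b_y=(-\kappa,y)$. Points $x,y$ are related exactly when $a_x\perp b_y$. The vectors $b_y$ lie on a strictly convex quadric in an affine hyperplane missing the origin. So any three of them are linearly independent.

Suppose the inequality fails by a fixed amount on a positive event, and condition on that event. Choose subspaces $P(x)\ni a_x$ and $Q(y)\subset b_y^\perp$, of fixed dimensions, such that $\{P\subset Q\}$ is positive and $\gamma=\dim Q-\dim P$ is least possible. Condition on $\{P\subset Q\}$. By minimality, $(P,Q)$ is reduced.

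If $\gamma=m$, then $P=\mathbb Ra_x$ and $Q=b_y^\perp$, and Proposition 5.1(b) applies. If $\gamma<m$, Proposition 5.1(a) applies. Either way,
$$h(P,Q)\lesssim m\,I(P;Q)\lesssim m\,I(x;y).$$

Every $y'$ with $Q\subset b_{y'}^\perp$ is related to $x$. By $(*)$, there are almost surely at most two such $y'$, so $h(y\mid Q)\approx0$. Similarly $h(x\mid P)\approx0$. Thus $h(x,y)\approx h(P,Q)$, a contradiction. ∎

### 5.3 A power saving on the 3-sphere

The next result is a spherical analogue of Zahl's theorem on unit distances in $\mathbb R^3$. The passage from pairs of points to circles is taken from [Z].

**Proposition 5.3.** *There is an absolute constant $c\in(0,1/2)$ such that two sets of at most $n$ points in $S^3$ determine $O(n^{3/2-c})$ related pairs.*

*Proof.* Otherwise there is a sequence of examples with at least $n^{3/2-o(1)}$ related pairs. Let $(x,y)$ be a uniformly random one. Then $h(x,y)\gtrsim3/2$ and $h(x),h(y)\lesssim1$.

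Three distinct points with a common related point are linearly independent, since $\kappa\ne0$. So they have at most two common related points. By (I1), condition $(*)$ therefore holds whenever $h(x\mid y)$ and $h(y\mid x)$ are almost surely bounded away from 0. The same is true conditionally on another variable. Proposition 5.2 now forces
$$h(x)\approx h(y)\approx1,\qquad h(x,y)\approx3/2,\qquad I(x;y)\approx1/2.$$

Form the nested partitions for $x$, with $Z=S^3$, $\Pi=\{\langle\cdot,y\rangle=\kappa\}$ and $\delta=0.01$. Let $t<1/4$. Since $h(x\mid z_t)\gtrsim1-3t>0$, the part $z_t$ almost surely contains three points. Then $(*)$ and (2) give $I(y;z_t)\gtrsim t$. Hence
$$h(y,z_t)\lesssim1+2t,\qquad h(x\mid y,z_t)\gtrsim\tfrac12-2t>0.$$
Proposition 5.2, conditioned on $z_t$, gives $\frac32-h(z_t)\lesssim3(\frac12-t)$. Therefore $h(x\mid z_t)\approx1-3t$. The same holds for the nested partitions for $y$.

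Call the parts for $x$ at $t=0.20$ *coarse*, and those at $t=0.24$ *fine*. Call the parts for $y$ at $t=0.23$ *blocks*. Fix a small $\varepsilon>0$, and discard the null set of pairs for which one of the preceding estimates, at these values of $t$, fails by more than $\varepsilon$. From now on we suppress factors $n^{O(\varepsilon)}$. The surviving pairs have these properties:

* there are at most $n^{0.6}$ coarse parts, each with at most $n^{0.4}$ points $x$;
* each fine part has at most $n^{0.28}$ points $x$;
* each block has at most $n^{0.31}$ points $y$;
* $(y,z_{0.24})$ takes at most $n^{1.48}$ values.

By Cauchy–Schwarz, there are at least $n^{3-1.48}=n^{1.52}$ triples $(x,x',y)$ in which $x\ne x'$ share a fine part and are both related to $y$. We show that there are at most $n^{1.51}$.

Let $S(x)$ be the 2-sphere of points related to $x$. There are at most $n^{1.28}$ pairs $\{x,x'\}$ sharing a fine part, and at most $n^{0.68}$ within each coarse part. We may ignore pairs for which $S(x)\cap S(x')$ has at most one point. For the others it is a circle, and distinct pairs give distinct circles.

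Project stereographically to $\mathbb R^3$. A surface of bounded degree contains $O(1)$ of the spheres $S(x)$, and $O(1)$ circles on each other such sphere. It therefore contains at most $n^{0.4}$ circles from one coarse part. Since $0.4<\frac23\cdot0.68$, Theorem C applies to the circles of each coarse part, after adding generic circles to bring their number up to $n^{0.68}$. In total it produces at most $n^{0.6+0.68\cdot4/3}\le n^{1.51}$ arcs.

Cut every circle at no more than $n^{0.23}$ further points, so that each arc lies in one block. There are still at most $n^{1.51}$ arcs and cut points.

It remains to count the occurrences of two consecutive points $y,y'$ on an arc. They share a block, so there are at most $n^{1.31}$ choices for them. The coarse part to which the arc belongs meets $S(y)\cap S(y')$, which lies on a circle. So there are at most $n^{0.2}$ choices for that part. These choices determine the arc. The total is at most $n^{1.51}$, a contradiction for small $\varepsilon$. ∎

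## 6. Simplices with $d-1$ or $d$ vertices

The following geometric lemma supplies condition $(*)$.

**Lemma 6.1.** *Let $V$ be a flexible cell in a Gram system of tuples $(y_1,\dots,y_s)$ in $\mathbb R^e$, where $e\le s+2$. If $y_1$ stays in an affine subspace $A$ of codimension 2, then $0\in A$.*

*Proof.* Let $F$ be the linear 2-plane normal to $A$. We must show that $y_1\perp F$ at some point of $V$. Write $Y_B=\operatorname{span}(y_l:l\in B)$. The vectors $y_l$ are independent, by Lemma 3.2.

When $y_l$ moves alone, it traces a curve on a sphere. Its displacements therefore span a space of dimension at least 2, and they are orthogonal to all the other vectors. For $l=1$ they are also orthogonal to $F$. Hence
$$\dim(F+Y_{\{2,\dots,s\}})\le e-2\le s,$$
so $F\cap Y_{\{2,\dots,s\}}\ne0$ throughout $V$.

Choose a minimal $B\subset\{2,\dots,s\}$ such that $F\cap Y_B\ne0$ on a nonempty open set $V'\subset V$. Then $B\neq\emptyset$. These conditions are closed, so by minimality we can shrink $V'$ until $F\cap Y_{B\setminus l}=0$ on $V'$ for all $l\in B$. At a point of $V'$, the space $M=F+Y_B$ then equals $F\oplus Y_{B\setminus l}$ for every $l\in B$.

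Move $y_l$ alone within $V'$, where $l\in B$. The space $M$ stays fixed. So the displacements of $y_l$ lie in the 2-plane $M\cap Y_{B\setminus l}^\perp$, and hence span it. As $y_1$ is orthogonal to these displacements, its projection to $M$ lies in $Y_{B\setminus l}$. This holds for every $l\in B$, and $\bigcap_{l\in B}Y_{B\setminus l}=0$. Thus $y_1\perp M\supset F$. ∎

An *$L$-core* is a nonempty finite set $X$ of tuples such that, for every $x\in X$ and every $i$, at least $L$ members of $X$ agree with $x$ outside coordinate $i$.

Suppose $X$ is an $L$-core in a Gram system with $e\le s+2$, and $A$ is an affine subspace of codimension 2 missing the origin. Then
$$|\{y\in X:y_1\in A\}|=O(|X|/L). \tag{6}$$
Indeed, split the part of the system where $y_1\in A$ into $O(1)$ cells. By Lemma 6.1, none is flexible. So each cell has an index $l$ such that it contains $O(1)$ of any set of tuples agreeing outside coordinate $l$. This proves (6).

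**Proposition 6.2.** *For each $d\ge4$ there is $L$ with the following property. Let $k\in\{d-1,d\}$, and let $X\subset A_1\times\dots\times A_k$ be an $L$-core of labelled congruent copies of a simplex in $\mathbb R^d$, with all $|A_i|\le n$. Then $|X|\le n^{\theta(d)}$.*

*Proof.* Write $\theta=\theta(d)$. Suppose there are counterexamples with $L\to\infty$, and hence $n\to\infty$. Let $(x_1,\dots,x_k)$ be uniform in $X$. Then $h(x_1,\dots,x_k)\ge\theta$ and $h(x_i)\lesssim1$.

**Step 1: an inequality for pairs.** Let $J$ be a set of $r\le2$ indices, write $x_J=(x_l)_{l\in J}$, and let $i,j\notin J$ be distinct. Call $(i,j\mid J)$ *oblique* if $J=\emptyset$, or if the components of $x_i$ and $x_j$ normal to $\operatorname{aff}(x_J)$ are not orthogonal. This depends only on the simplex. We claim that in the oblique case
$$h(x_j\mid x_i,x_J)\lesssim\frac{(d-r)\,h(x_j\mid x_J)-h(x_i\mid x_J)}{d-r+1}. \tag{7}$$

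If $r=0$, put $(x,y)=(x_i,x_j)$. Otherwise, given $x_J$, let $x,y\in S^{d-r}$ be the normalised normal components of $x_i,x_j$. Inequality (7) is a rearrangement of Proposition 5.2 with $m=d-r$, conditioned on $x_J$. By symmetry, it suffices to check the first half of $(*)$.

Fix $x_J$ and $x_j$. The other $s=k-r-1$ vertices are determined by their components normal to $\operatorname{aff}(x_J,x_j)$. These components are uniformly distributed on an $L$-core in a Gram system in $\mathbb R^{d-r}$, and $d-r\le s+2$. Let $y,y',y''$ be distinct and have a common related point.

* If $r=0$, the component of $x_i$ is $x-y$. The points equidistant from $y,y',y''$ form an affine subspace of codimension 2 that misses $y$.
* If $r\ge1$, the component of $x_i$ is a fixed nonzero multiple of $v=x-\kappa y\in y^\perp$. The vectors $y,y',y''$ are linearly independent. So the equations $\langle x,y'\rangle=\langle x,y''\rangle=\kappa$ define an affine subspace of codimension 2 in $y^\perp$. It misses $v=0$, because $\kappa\langle y,y'\rangle\ne\kappa$.

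By (6), the conditional probability that $x$ is related to both $y'$ and $y''$ is $O(1/L)$. This proves $(*)$, and hence (7).

**Step 2: ordering the vertices.** For each outcome, choose a triple $K$ of indices maximising $h(x_K)$. If $k\ge4$, give the label 4 to an index $j\notin K$ maximising $h(x_j\mid x_K)$.

The projection of $x_4$ to the plane of the triangle $x_K$ misses at least one of its three side lines. Give the label 3 to the opposite vertex. Then $(3,4\mid\{1,2\})$ is oblique. If $k=3$, choose the label 3 arbitrarily. The projection of $x_3$ to the opposite side line differs from at least one of that side's endpoints. Give such an endpoint the label 1. Then $(2,3\mid\{1\})$ is oblique.

We now work on a positive event on which the labelling is constant, without changing the probabilities that define $h$.

**Step 3: summing.** Put $a_l=h(x_l\mid x_1,\dots,x_{l-1})$, with $a_4=0$ if $k=3$. Put $b=(d-a_1)/(d+1)$. Applying (7) with $r=0,1,2$ gives
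$$a_2,\ h(x_3\mid x_1)\lesssim b,\qquad a_3\lesssim\frac{(d-1)b-a_2}{d},\qquad a_4\lesssim\frac{d-3}{d-1}\,a_3. \tag{8}$$
The last inequality uses $h(x_4\mid x_1,x_2)\le a_3$, which holds by the choice of $K$.

Given $x_1,x_2,x_3$, the normal components of the remaining vertices lie in a Gram system in $\mathbb R^{d-2}$. Since $\theta(d-2)=\theta-1$, Proposition 3.1(a) and (I5) give
$$h(x_1,\dots,x_k)\lesssim a_1+a_2+a_3+(\theta-1)a_4\lesssim a_1+a_2+\tau a_3,$$
where $\tau=1+(\theta-1)\frac{d-3}{d-1}\le d$. Substitute the bound for $a_3$, then $a_2\lesssim b$, then $a_1\lesssim1$. At each stage the substituted quantity has a nonnegative coefficient. We obtain
$$h(x_1,\dots,x_k)\lesssim\beta:=1+\frac{d-1}{d+1}\Big(1+\tau\,\frac{d-2}{d}\Big)=\theta-\frac{2(d-1)(3\theta-d-2)}{d(d+1)}.$$

If $d\ge6$, then $3\theta>d+2$. So $\beta<\theta$, a contradiction. If $d=4$ or $5$, then $\beta=\theta$, and we use Proposition 5.3 together with (I5).

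For $d=5$, the oblique pair $(3,4\mid\{1,2\})$ lies on $S^3$. Hence $a_3+a_4\lesssim(\frac32-c)a_3$. This lets us replace $\tau$ by $\tau-\frac43c$, which makes $\beta$ strictly smaller than $\theta$.

For $d=4$, the oblique pair $(2,3\mid\{1\})$ lies on $S^3$. Hence $a_2+a_3\lesssim(\frac32-c)b$. By (8), $a_2+4a_3\lesssim3b$. Since $\tau=4/3$,
$$a_1+a_2+\tau a_3=a_1+\tfrac89(a_2+a_3)+\tfrac19(a_2+4a_3)\lesssim a_1+\big(\tfrac53-\tfrac89c\big)b\lesssim2-\tfrac8{15}c.$$

Both cases contradict $h(x_1,\dots,x_k)\ge\theta$. ∎

## 7. Proofs of the main results

**Upper bounds in Theorem 1.** The bound $n^k$ is trivial. Proposition 3.1(b) gives $O(n^{\theta(d)})$ for $k\le d-2$.

Treat $k=d-1$ and then $k=d$ as follows. Take $L$ from Proposition 6.2 and start with all labelled copies of the simplex. Whenever a labelled facet belongs to at least one but fewer than $L$ of the remaining copies, delete those copies. Each labelled facet is used at most once. By the case $k-1$, only $O(Ln^{\theta(d)})$ copies are deleted. What remains is empty or an $L$-core, and so has at most $n^{\theta(d)}$ members.

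For $k=d+1$, a facet determines the last vertex up to two choices. Finally, a congruent copy of any finite set is determined by the image of a maximal affinely independent subset.

**Lower bounds in Theorem 1.** This is the known Lenz construction; see [FK]. Write $\mathbb R^d$ as an orthogonal sum of $\lfloor d/2\rfloor$ subspaces. All are planes, except for one 3-space when $d$ is odd. Choose $\Theta(n)$ unit vectors in each subspace, and add the origin.

In a plane, use vertices of inscribed squares, which give $\Theta(n)$ orthogonal pairs. In the 3-space, use normalised homogeneous coordinates of points and lines with $\Omega(n^{4/3})$ incidences, which give $\Omega(n^{4/3})$ orthogonal pairs [EHP].

If $k\le\lfloor d/2\rfloor$, take one vector from each of $k$ subspaces. This gives $\Omega(n^k)$ congruent simplices. For larger $k$, take one vector or an orthogonal pair from each plane, and an orthogonal pair from the 3-space if there is one. Add the origin when $d$ is odd and $k=d$. This gives $\Omega(n^{\theta(d)})$ congruent simplices. ∎

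**Proof of Corollary 2.** For part 1, it suffices to count labelled similar copies of a simplex with $2\le k\le d+1$ vertices. Fix the image of the first vertex. For each scale factor $\rho$, let $n_\rho$ be the number of points at one of the $k-1$ required distances from it. Then $\sum_\rho n_\rho\le kn$. By Theorem 1, there are $O(\sum_\rho n_\rho^{\theta(d)})=O(n^{\theta(d)})$ copies with this first vertex. Sum over its $n$ choices.

For part 2, recall that the digraph has an arc from $x$ to $y$ when $|x-y|=r(x)$, for a given positive function $r$. A complete subdigraph is a regular simplex of side $\rho$ in a level set $r^{-1}(\rho)$. Summing Theorem 1 over the level sets gives the upper bound. The construction above, with $r\equiv\sqrt2$, gives the lower bound. ∎
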